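# Effective divisors outside the Noether–Lefschetz cone on moduli spaces of K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal F_{2d}$ be the moduli space of quasi-polarized K3 surfaces of degree $2d$. Peterson asked whether its effective cone is generated by the irreducible Noether–Lefschetz divisors. We show that the answer is no for every $d\notin\{1,2,4\}$. The proof produces modular forms that vanish along the unigonal divisor to higher order, relative to their weight, than any holomorphic Borcherds product.

## 1. Introduction

Let $\mathrm{Eff}(\mathcal F_{2d})\subset\mathrm{Pic}_{\mathbb R}(\mathcal F_{2d})$ be the cone of effective divisors. Let $\mathrm{Eff}^{NL}(\mathcal F_{2d})$ be the subcone generated by the irreducible Noether–Lefschetz (NL) divisors.

**Question** (Peterson [Pe, Question 3.19]). Is $\mathrm{Eff}^{NL}(\mathcal F_{2d})=\mathrm{Eff}(\mathcal F_{2d})$?

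### Previous results

Bergeron, Li, Millson and Moeglin [BLMM] proved that the NL divisors span $\mathrm{Pic}_{\mathbb Q}(\mathcal F_{2d})$. Bruinier and Möller [BM] proved that the NL cone is rational polyhedral. Barros, Beri, Flapan and Williams [BBFW] gave explicit generators for it.

Barros, Flapan and Zuffetti [BFZ] showed that many NL divisors, including the unigonal divisor, are extremal in the pseudo-effective cone. They also proved that the NL cone and the pseudo-effective cone coincide for one four-dimensional orthogonal modular variety. They record that for $\mathcal F_{2d}$ the answer was not known for any value of $d$.

### The new result

Let $\lambda$ be the Hodge class, and let $H$ be the unigonal divisor, normalized as in §2. Put
$$\tau(d)=\sup\{t:\lambda-tH\in\mathrm{Eff}\},\qquad \tau^{NL}(d)=\sup\{t:\lambda-tH\in\mathrm{Eff}^{NL}\},$$
and
$$T_d=(3492\,d^{10})^{1/19}=1.5363\ldots\cdot d^{10/19}.$$

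**Theorem.**

1. *If $d=3$ or $d\ge5$, then*
$$\tau^{NL}(d)\le T_d-1<\tau(d).$$
*In particular, $\mathcal F_{2d}$ contains a prime divisor whose class is not a nonnegative combination of irreducible NL divisors.*
2. *For all $d\geq3$ we have $\tau^{NL}(d)\le1.77\sqrt d-1$. Consequently $\tau(d)/\tau^{NL}(d)\to\infty$ as $d\to\infty$.*

Peterson's conditional statements on the Kodaira dimension of $\mathcal F_{2d}$ concern values $d\ge16$ and rest on using the NL cone in place of the effective cone. The theorem shows that the two cones differ in all of those degrees. We make no claim about the Kodaira dimension itself. We do not decide the cases $d=1,2,4$; see §7.

### Method

Our argument resembles Kondō's in [Ko, §10]. He starts with automorphic forms for which he knows the weight, the poles and some forced zeros. He then computes in Borcherds' obstruction space. There the cusp forms constrain the multiplicities in a Heegner divisor, and the Eisenstein series gives the weight. The known zeros and poles account for the whole weight, so his forms have Heegner divisors.

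We make a similar comparison and reach the opposite conclusion. A dimension count gives forms with a forced zero of high order along $H$ (§3). An explicit element of the obstruction space shows that no effective NL divisor of the same weight can contain $H$ with this multiplicity (§§4–6).

The dimension count is of the kind used in [GHS2] to bound obstructions coming from ramification divisors. The product $\theta E_{10}$ below encodes restriction to $H$, as in the pull-back formula used in [BFZ]. Poincaré series were applied to NL cones in [BBFW].

## 2. Notation and quoted results

Until §7 we assume $d\ge3$. Put
$$L=U^{\oplus2}\oplus E_8(-1)^{\oplus2},\qquad \Lambda=L\oplus\mathbb Zh,\qquad (h,h)=-2d.$$
Then $\mathcal F_{2d}=\Gamma\backslash\mathcal D$, where $\Gamma=\widetilde{\mathrm O}^+(\Lambda)$ and $\mathcal D$ is the type IV domain of $\Lambda$. We identify $\mathbb Q$-divisors on $\mathcal F_{2d}$ with their pull-backs to $\mathcal D$. The divisor of a modular form of weight $N$ then has class $N\lambda$.

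Identify $\Lambda^\vee/\Lambda$ with $\mathbb Z/2d$ by means of the generator $h/2d$. Let
$$I=\{(m,\gamma):\ \gamma\in\mathbb Z/2d,\ \ m\in\gamma^2/4d+\mathbb Z,\ \ m>0\}.$$
For $i=(m,\gamma)\in I$ let
$$Z_i=\sum_{v\in\gamma+\Lambda,\ (v,v)=-2m}v^\perp ,$$
and let $P_i$ be the same sum over those $v$ that are primitive in $\Lambda^\vee$. Up to positive factors, the $P_i$ are the irreducible NL divisors. Möbius inversion gives (see [BM])
$$P_{m,\gamma}=\sum_{n\ge1}\mu(n)\sum_{\substack{n\sigma=\gamma\\ (m/n^2,\sigma)\in I}}Z_{m/n^2,\sigma}.\tag{1}$$

The unigonal divisor is $H=P_{1/4d,\,1}$. By Eichler's criterion it is the sum of the distinct $\Gamma$-translates of $h^\perp$, each with multiplicity one. We write $\operatorname{ord}(D)$ for the multiplicity of $h^\perp$ in a divisor $D$.

### The obstruction space

Write $e(x)=\exp(2\pi\sqrt{-1}\,x)$, $k=21/2$ and $\nu=k-1=19/2$. Let $\rho$ be the dual Weil representation of $\Lambda$. It equals the Weil representation of the rank one lattice $\langle2d\rangle$. The standard generators of $\mathrm{Mp}_2(\mathbb Z)$ act by
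$$\mathfrak e_\gamma\mapsto e(\gamma^2/4d)\,\mathfrak e_\gamma,\qquad \mathfrak e_\gamma\mapsto\frac{e(-1/8)}{\sqrt{2d}}\sum_{\gamma'}e(-\gamma\gamma'/2d)\,\mathfrak e_{\gamma'}.$$

A holomorphic modular form $f$ of weight $k$ for $\rho$ is an *almost cusp form* if its constant term is a multiple of $\mathfrak e_0$. We write $f[m,\gamma]$ for the real part of the coefficient of $q^m\mathfrak e_\gamma$.

**Fact A.** *For every almost cusp form $f$ there is a linear form $\ell_f$ on $\mathrm{Pic}_{\mathbb R}(\mathcal F_{2d})$ with*
$$\ell_f(Z_i)=f[i]\quad(i\in I),\qquad \ell_f(\lambda)=-f[0,0].$$

Indeed, the space of almost cusp forms has a basis with rational coefficients, and the rational almost cusp forms are dual to $\mathrm{Pic}_{\mathbb Q}(\mathcal F_{2d})$ in this way. This combines [Bo], [McG], [Br2] and [BLMM]. See [Pe, Theorem 3.15] or [BBFW, §2.2].

### Volumes

**Fact B** ([GHS1]). *Let $\Gamma'$ be an arithmetic group acting on a type IV domain of dimension $n\geq 3$. Then*
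$$\dim M_N(\Gamma')=\frac2{n!}\operatorname{vol}_{HM}(\Gamma')N^n+O(N^{n-1}),$$
*where $N$ is taken even if $-1\in\Gamma'$. With $B_j$ the Bernoulli numbers, the volumes we need are*
$$V_L:=\operatorname{vol}_{HM}(\mathrm O^+(L))=2^{-9}\,\frac{|B_2B_4\cdots B_{18}|}{18!!}\cdot\frac{|B_{10}|}{10},$$
$$V_\Gamma:=\operatorname{vol}_{HM}(\Gamma)=\Big(\frac d2\Big)^{10}\prod_{p\mid d}(1+p^{-10})\cdot\frac{|B_2B_4\cdots B_{20}|}{20!!}.$$

Since $|B_{10}|=5/66$ and $|B_{20}|=174611/330$, we get
$$\frac{2V_\Gamma}{V_L}=\frac{174611}{50}\,d^{10}\prod_{p\mid d}(1+p^{-10})>T_d^{19}.\tag{2}$$

## 3. Modular forms with a zero of high order

**Proposition 1.** $\tau(d)>T_d-1$.

*Proof.* By (2) there is a rational number $t>T_d-1$ with $(1+t)^{19}<2V_\Gamma/V_L$.

View $F\in M_N(\Gamma)$ as a function of degree $-N$ on the affine cone over $\mathcal D$. Suppose that $F$ vanishes to order at least $n$ along $h^\perp$. The restriction of $F(z)/(z,h)^n$ to $h^\perp$ is holomorphic and homogeneous of degree $-(N+n)$. It is invariant under $\mathrm O^+(L)\subset\Gamma$, so it lies in $M_{N+n}(\mathrm O^+(L))$. It is zero exactly when $F$ vanishes to order at least $n+1$.

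Since $-1\in\mathrm O^+(L)$, the space $M_{N+n}(\mathrm O^+(L))$ is zero when $N+n$ is odd. So the forms vanishing to order at least $tN$ have codimension in $M_N(\Gamma)$ at most
$$\sum_{\substack{0\le n<tN\\ N+n\text{ even}}}\dim M_{N+n}(\mathrm O^+(L))=\frac{V_L\big((1+t)^{19}-1\big)}{19!}N^{19}+O(N^{18}).$$
For large even $N$ this is smaller than $\dim M_N(\Gamma)=2V_\Gamma N^{19}/19!+O(N^{18})$.

Hence some nonzero $F\in M_N(\Gamma)$ has $\operatorname{div}F\ge tNH$, and $\lambda-tH$ is effective. ∎

## 4. Estimates for Fourier coefficients

Put
$$A=\frac{(2\pi)^k}{\Gamma(k)}=212.105\ldots,\qquad w(m,\gamma)=\frac{A\,m^\nu}{\sqrt{2d}},\qquad \delta=0.00102,$$
and let $o=(1,0)\in I$. For $x\ge0$ define
$$B(x)=\sum_{n\ge0}\frac{(-4\pi^2x)^n}{n!\,k(k+1)\cdots(k+n-1)}=\Gamma(k)\,(2\pi\sqrt x)^{-\nu}J_\nu(4\pi\sqrt x),$$
$$G(x)=\exp(-3.75x-0.6x^2).$$

**Lemma 2.**

- (a) $|B(x)|\le1$ for all $x\geq 0$.
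- (b) On $[0,1]$ the function $B$ is positive and decreasing, and $B\le G$.
- (c) $B(3/4)<0.0352$, and $|B(x)|\le B(1)<0.00665$ for $x\ge1$.

*Proof.* Part (a) follows from Poisson's integral for $J_\nu$.

The first positive zeros of $J_{19/2}$ and $J_{21/2}$ are $13.91\ldots>4\pi$ and $15.03\ldots>4\pi\sqrt{1.4}$ respectively [AS, Table 10.6]. The derivative $B'(x)$ is a negative multiple of $J_{21/2}(4\pi\sqrt x)$. So $B$ is positive on $[0,1]$ and decreasing on $[0,1.4]$.

By the product expansion of $J_\nu$, on $[0,1]$ the function $\log B$ is given by a power series with no positive coefficients. It begins $-3.7598\ldots x-0.6146\ldots x^2$. This proves (b).

Summing the series gives $B(3/4)=0.035106\ldots$ and $B(1)=0.006639\ldots$. For $x\ge1.4$, the bound $|J_\nu|\le1$ gives
$$|B(x)|\le(2\pi/A)\,1.4^{-19/4}<0.006.$$
Together with the monotonicity on $[1,1.4]$, this proves (c). ∎

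For $j=(m_j,\gamma_j)\in I\cup\{(0,0)\}$ consider the Poincaré series
$$\mathcal P_j=\frac14\sum_M\,(q^{m_j}\mathfrak e_{\gamma_j})|_{k,\rho}M ,$$
where $M$ runs over the cosets of the translation subgroup in $\mathrm{Mp}_2(\mathbb Z)$. For $j\in I$ this is a cusp form. The series $\mathcal E=\mathcal P_{(0,0)}$ is the Eisenstein series with constant term $\mathfrak e_0$. Write $\bar\jmath=(m_j,-\gamma_j)$.

**Lemma 3.** *For $i=(m,\gamma)\in I$,*
$$\mathcal P_j[i]=\tfrac12(\mathbf 1_{i=j}+\mathbf 1_{i=\bar\jmath})-w(i)\Big(\cos\frac{\pi\gamma\gamma_j}{d}\,B(mm_j)+R_{ij}\Big),\qquad |R_{ij}|\le\delta.$$
*If $d$ is odd, then $|R_{oo}|\le0.00004$.*

*Proof.* Let $c$ be the lower left entry of $M$. The cosets with $c=0$ give the first term. By the usual unfolding [Br1, §1.2], the other cosets contribute
$$e(-k/4)\,A\,m^\nu\sum_{c\ge1}c^{-k}\,B(mm_j/c^2)\,K_c$$
to the coefficient. Here $K_c$ is the average, over $\pm\gamma_j$, of a Kloosterman sum with $\varphi(c)$ terms. Each term is a root of unity times a matrix entry of some $\rho(M)^{-1}$, where $M$ has lower left entry $c$.

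We have $K_1=e(1/8)(2d)^{-1/2}\cos(\pi\gamma\gamma_j/d)$ and $e(-k/4)e(1/8)=-1$. This gives the main term.

Apply Shintani's formula [Br1, Proposition 1.1] to the lattice $\langle2d\rangle$. It expresses each entry of the unitary matrix $\rho(M)$ as $(2dc)^{-1/2}$ times a sum of $c$ roots of unity. Hence $|K_c|\le\varphi(c)\sqrt{c/2d}$. By Lemma 2(a),
$$|R_{ij}|\le\sum_{c\ge2}\varphi(c)c^{-10}=\frac{\zeta(9)}{\zeta(10)}-1<0.001013.$$

For $c=2$, the sum in Shintani's formula for the $(0,0)$ entry is a multiple of $1+(-1)^d$. So for odd $d$ and $i=j=o$, the term $2^{-10}$ can be omitted. ∎

Now let
$$\theta=\sum_{a\in\mathbb Z}q^{a^2/4d}\mathfrak e_a,\qquad E_{10}=1-264\sum_{n\ge1}\sigma_9(n)q^n.$$
The series $\theta$ has weight $1/2$ for $\rho$. So $\theta E_{10}$ is an almost cusp form with constant term $\mathfrak e_0$.

The vectors of $\Lambda^\vee$ proportional to $h$ are the vectors $ah/2d$. Hence $\theta[i]=\operatorname{ord}(Z_i)$, and
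$$(\theta E_{10})[i]=\operatorname{ord}(Z_i)-\frac{264\sqrt{2d}}A\,\beta(i)\,w(i),\tag{3}$$
where
$$\beta(m,\gamma)=m^{-\nu}\sum_{\substack{a\equiv\gamma\ (2d)\\ a^2<4dm}}\sigma_9\Big(m-\frac{a^2}{4d}\Big)\ \ge0.$$

**Lemma 4.** *We have $\beta(o)=1$, and $\beta(i)=0$ for every other $i$ with $m\le1$. For $m>1$,*
$$\beta(i)\le\beta_d:=\max\Big\{\Big(1+\frac1{4d}\Big)^{-\nu},\ 0.709\Big\}.$$

*Proof.* The argument of $\sigma_9$ is a positive integer, which gives the statements for $m\le1$.

Suppose $1<m<2$. Only integers $a$ with $a^2=4d(m-1)$ contribute, and if there is one then $m\ge1+1/4d$. A single such $a$ gives $\beta=m^{-\nu}$. If both $a$ and $-a$ contribute, then $d\mid a$. In that case $m\ge7/4$ and $\beta=2m^{-\nu}<0.709$.

Suppose $m\ge2$. The inequalities $\sigma_9(n)\le\zeta(9)n^9$ and $1-x\le \exp(-x)$, followed by Poisson summation, give
$$\beta(i)\le\frac{\zeta(9)}{\sqrt m}\sum_{a\equiv\gamma\ (2d)}\exp\Big(-\frac{9a^2}{4dm}\Big)=\zeta(9)\sqrt{\frac{\pi}{9d}}\sum_{n\in\mathbb Z}\exp\Big(-\frac{\pi^2n^2m}{9d}\Big)\cos\frac{\pi n\gamma}d.$$
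The right side is at most its value at $m=2$, $\gamma=0$. That value is
$$\frac{\zeta(9)}{\sqrt2}\sum_{n\in\mathbb Z}\exp(-9dn^2/2)<0.709.\qquad∎$$

## 5. A linear form that is positive on all NL divisors

Let $S=\{j\in I:m_j<1\}$. It has one element for each $\gamma\in\mathbb Z/2d$ with $4d\nmid\gamma^2$, and the corresponding $m_j$ is the fractional part of $\gamma^2/4d$.

Given parameters $\varepsilon\ge0$ and $0<\alpha<1$, put
$$u(m)=\max\{\varepsilon B(m)-\alpha,\,0\},\qquad s_j=u(m_j)\,w(j)\quad(j\in S),$$
$$\eta=\sum_{j\in S}s_j,\qquad \xi=\sum_{j\in S}s_jB(m_j)\le\eta.$$
Also put
$$n_d=\frac{\sqrt{2d}}A-0.00767\quad(d>3),\qquad n_3=\frac{\sqrt6}A-0.00669.$$

**Proposition 5.** *Let $T>1$ and $r\ge264\sqrt{2d}/(AT)$. Suppose that*

- (C0) $\varepsilon\le26$, $\ \varepsilon\sqrt{2d}\le A$ and $\eta\le0.17$;
- (C1) $\alpha+\eta+0.00102\,\varepsilon\le0.9986$;
- (C2) $r+\xi\le0.9986+\varepsilon n_d$;
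- (C3) $r\beta_d+\xi+0.00767\,\varepsilon\le0.9986$.

*Then there is a linear form $\ell$ on $\mathrm{Pic}_{\mathbb R}(\mathcal F_{2d})$ such that $\ell(P_i)>0$ for all $i\in I$, and $\ell(\lambda-tH)<0$ for all $t\ge T-1$. In particular $\tau^{NL}(d)\le T-1$.*

*Proof.* Let $\ell=\ell_f$, where
$$f=\frac1T\,\theta E_{10}-\mathcal E+\varepsilon\,\mathcal P_o+\sum_{j\in S}s_j\mathcal P_j.$$
Then $\ell(\lambda)=1-1/T$. For a divisor $D$ put $\ell'(D)=\ell(D)-\operatorname{ord}(D)/T$. This is a linear function on divisors.

**Step 1: Heegner divisors.** We claim that
$$0.0002\,w(i)\le\ell'(Z_i)\le30\,w(i)\qquad\text{for all } i\in I.\tag{4}$$
Let $i=(m,\gamma)$. Since $s_j=s_{\bar\jmath}$, Lemma 3 and (3) give
$$\begin{aligned}\frac{\ell'(Z_i)}{w(i)}={}&1+u(m)\mathbf 1_{i\in S}+\frac{\varepsilon\sqrt{2d}}A\mathbf 1_{i=o}-\frac{264\sqrt{2d}}{AT}\beta(i)\\&-\varepsilon\big(B(m)+R_{io}\big)-\sum_{j\in S}s_j\cos\frac{\pi\gamma\gamma_j}d\,B(mm_j)+R,\end{aligned}\tag{5}$$
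where $|R|\le\delta(1+\eta)<0.0012$.

By Lemma 2, the sum over $S$ has absolute value at most $\eta$. If $m\ge1$ it has absolute value at most $\xi$, because then $|B(mm_j)|\le B(m_j)$. Using Lemmas 2, 3 and 4, we bound the right side of (5) from below in three cases.

- If $m<1$, it is at least $1-\alpha-\delta\varepsilon-\eta-0.0012$.
- If $i=o$, it is at least $1+\varepsilon n_d-r-\xi-0.0012$. For $d=3$ this uses the last sentence of Lemma 3.
- If $m\ge1$ and $i\ne o$, it is at least $1-r\beta_d-0.00767\varepsilon-\xi-0.0012$.

By (C1), (C2) and (C3) respectively, each of these is at least $0.0002$.

For the upper bound, use (C0) together with $u\le\varepsilon$, $\beta\ge0$ and $B\ge-0.00665$. The right side of (5) is at most
$$1+26+1+26\cdot0.00767+0.17+0.0012<30.$$
This proves (4).

**Step 2: irreducible divisors.** The equation $n\sigma=\gamma$ has at most $n$ solutions in $\mathbb Z/2d$, and $w(m/n^2,\sigma)=n^{-19}w(m,\gamma)$. So (1) and (4) give
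$$\ell'(P_i)\ge w(i)\Big(0.0002-30\sum_{n\ge2}n^{-18}\Big)>0,$$
since the sum is less than $4\cdot10^{-6}$.

Thus $\ell(P_i)>\operatorname{ord}(P_i)/T\ge0$ for all $i$. In particular $\ell(H)>1/T$. For $t\ge T-1$ we obtain
$$\ell(\lambda-tH)<\frac{T-1-t}{T}\le0.\qquad∎$$

## 6. Proof of the Theorem

For part 1 take $T=T_d$ and
$$r=1.146\,d^{-1/38}.$$
This is allowed, because $264\sqrt2/(A\cdot3492^{1/19})=1.1457\ldots$. We verify (C0)–(C3) in three ranges of $d$.

### 6.1. The range $d\ge200$

Take $\varepsilon=0$ and $\alpha=1/2$, so that $\eta=\xi=0$. All four conditions hold, since $r\le1.146\cdot200^{-1/38}<0.997$.

### 6.2. The range $16\le d<200$

Take
$$\varepsilon=\frac{70}d-0.35,\qquad\alpha=0.98.$$
Then $0<\varepsilon\le4.025$. We first show that
$$\xi\le\eta\le0.002\,\varepsilon.\tag{6}$$

Let $0.2<p<1$ with $p\le\alpha/\varepsilon$. Since $|S|\le2d$ and $B(m)\le \exp(-3.75m)$ on $[0,1]$,
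$$\eta\le\varepsilon A\sqrt{2d}\,M(p),\qquad M(p):=\max_{m\ge0}\,m^\nu\big(\exp(-3.75m)-p\big).$$
Put $y=\log(1/p)$ and $m_0=y/3.75$. The maximum is attained at some $m=m_0(1-x)$ with $0\le x\le1$. There we have
$$m^\nu\le m_0^\nu \exp(-\nu x),\qquad \exp(-3.75m)-p\le pyx\exp(yx).$$
Maximizing the product over $x$ gives
$$M(p)\le\frac{p\,y\,m_0^\nu}{\mathrm e\,(\nu-y)},\qquad \mathrm e=2.718\ldots$$

- For $16\le d\le19$ take $p=0.243$. Then $M(p)<1.5\cdot10^{-6}$ and $A\sqrt{2d}<1310$.
- For $20\le d<200$ take $p=0.311$. Then $M(p)<2.6\cdot10^{-7}$ and $A\sqrt{2d}<4250$.

This proves (6). Conditions (C0) and (C1) follow at once.

**Condition (C2).** Put $z=d^{-1/2}$. By (6) and $\sqrt2/A>0.00666$, it suffices to show that
$$\Phi(z)=(70z^2-0.35)\Big(\frac{0.00666}z-0.0097\Big)+0.9986-1.146\,z^{1/19}$$
is nonnegative on $[200^{-1/2},1/4]$. We have
$$\Phi''(z)=-1.358-2\cdot0.002331\,z^{-3}+1.146\cdot\tfrac{18}{361}\,z^{-37/19}.$$
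The arithmetic–geometric mean inequality for three terms gives
$$1.358+2\cdot0.002331z^{-3}\ge0.058z^{-2}.$$
The last term of $\Phi''$ is at most $0.0572z^{-2}$ for $z\le1$. So $\Phi$ is concave. At the endpoints, $\Phi(1/4)>0.001$ and $\Phi(200^{-1/2})>0.001$. This proves (C2).

**Condition (C3).** In this range $\beta_d=(1+1/4d)^{-\nu}$, and $\log\beta_d\le-2.356/d$. By (6) it suffices to show that $r\beta_d\le1-v$, where
$$v=0.0014+0.0097\varepsilon=\frac{0.679}d-0.001995\in(0,0.0405).$$
For such $v$,
$$-\log(1-v)\le1.021v\le\frac{0.694}d-0.002.$$
Taking logarithms, it is therefore enough to have
$$\log1.146-0.002\le\frac{\log d}{38}+\frac{1.662}d.$$
The left side is less than $0.1343$. The minimum of the right side over all real $d>0$ is $(1+\log63.156)/38>0.1354$. This proves (C3).

### 6.3. The cases $d=3$ and $5\le d\le15$

We use the parameters in the table below. The bounds for $\eta$ and $\xi$ are obtained by replacing $B$ with $G$ in the finite sums that define them, which Lemma 2(b) allows. There is one exception. For $d=3$ and $m=3/4$ we use Lemma 2(c), which gives $u(3/4)=0$.

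| $d$ | $\varepsilon$ | $\alpha$ | $r\le$ | $\eta\le$ | $\xi\le$ | $\varepsilon n_d\ge$ | $\beta_d\le$ |
|---|---|---|---|---|---|---|---|
| 3 | 25.5 | 0.90 | 1.1134 | 0.031 | 0.0082 | 0.1238 | 0.709 |
| 5 | 18 | 0.82 | 1.0985 | 0.147 | 0.025 | 0.1302 | 0.709 |
| 6 | 13 | 0.82 | 1.0933 | 0.100 | 0.016 | 0.1125 | 0.709 |
| 7 | 11 | 0.82 | 1.0889 | 0.143 | 0.016 | 0.1096 | 0.717 |
| 8 | 10 | 0.82 | 1.0850 | 0.162 | 0.021 | 0.1118 | 0.747 |
| 9 | 8 | 0.82 | 1.0817 | 0.032 | 0.006 | 0.0986 | 0.771 |
| 10 | 7 | 0.82 | 1.0787 | 0.017 | 0.004 | 0.0938 | 0.791 |
| 11–15 | 6 | 0.82 | 1.0760 | 0.015 | 0.004 | 0.0866 | 0.855 |

For example, take $d=5$. The classes $\gamma=\pm1,\pm2,\pm3,\pm4,5$ give $m=\frac1{20},\frac15,\frac9{20},\frac45,\frac14$. Their total contributions to $\eta$ are at most $10^{-6}$, $0.0003$, $0.1451$, $0$ and $0.0008$ respectively.

In each row, (C0)–(C3) follow by substituting the entries.

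### 6.4. Conclusion

For $d=3$ and $d\geq5$, Propositions 1 and 5 give $\tau^{NL}(d)\le T_d-1<\tau(d)$. The linear form $\ell$ is negative on the effective class $\lambda-tH$ constructed in Proposition 1. Hence $\ell$ is negative on some prime divisor, and the class of that divisor lies outside $\mathrm{Eff}^{NL}(\mathcal F_{2d})$. This proves part 1.

For part 2, apply Proposition 5 with $T=1.77\sqrt d$, $r=0.995$, $\varepsilon=0$ and $\alpha=1/2$. This gives the stated bound. Combined with Proposition 1, it yields
$$\frac{\tau(d)}{\tau^{NL}(d)}>\frac{T_d-1}{1.77\sqrt d-1},$$
and the right side grows like $d^{1/38}$. ∎

## 7. The three remaining degrees

The relations in [Pe, Table 1] give
$$\tau^{NL}(2)\ge\tfrac{13}9,\qquad\tau^{NL}(3)\ge\tfrac{83}{49},\qquad\tau^{NL}(4)\ge\tfrac{23}{10}.$$
The corresponding values of $T_d-1$ are about $1.21$, $1.74$ and $2.19$. So for $d=2$ and $d=4$ the inequality $\tau^{NL}(d)\le T_d-1$ is false: a Borcherds product already vanishes along $H$ to higher order than the dimension count guarantees. The same happens for $d=1$. Peterson's question remains open in the three degrees $2d=2,4,8$.
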